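\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\epfv}{\hspace*{\fill}\mbox{$\rule{1ex}{1.4ex}$}\medskip}
\newcommand{\pf}{\noindent {\em Proof.} }
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\vac}{{\bf 1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\Res}{Res}
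\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rad}{rad}

\begin{document}
\title[Derivations and logarithmic modules]{Derivations of vertex operator algebras and logarithmic modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We prove that every derivation of a strongly rational vertex operator algebra $V$ is inner, so that $\Aut(V)$ is finite when $V_1=0$. More generally, we prove the conjecture of Huang and Qi on the first cohomology of $V$ with coefficients in an $\N$-graded module. Both statements follow from a result on simple, self-dual, $C_2$-cofinite algebras with a rigid, not necessarily semisimple, module category. For such $V$, a derivation that kills the conformal vector is the zero mode of a current in a larger, possibly logarithmic, module. As a consequence, the outer derivations of $V$ are given by $\Ext^2(V,V)$. The current is obtained by differentiating a puncture operator, which we construct by modular invariance.
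\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

A vector $J$ of weight one in a vertex operator algebra $V$ defines a derivation $J_0$, and thus a one-parameter group of automorphisms. Noether's theorem suggests that every continuous symmetry should come from a current in this way.

In 2002, Dong and Griess \cite{DG} proved that $\Aut(V)$ is an algebraic group whenever $V$ is finitely generated. It has been expected since then that a strongly rational $V$ has only inner derivations, and in particular that $\Aut(V)$ is finite if $V_1=0$. There is also a version with coefficients, modeled on Whitehead's first lemma. Huang \cite{H4} identified the first cohomology of $V$ with a space of derivations. Huang and Qi \cite{HQ} derived complete reducibility results from the assumption that all derivations are zero modes, and conjectured a converse. Qi \cite{Q} confirmed the conjecture, with coefficients in any $\N$-graded module, for affine algebras of positive integral level, Virasoro minimal models and lattice algebras. To our knowledge, both problems have been solved only for particular families.

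In logarithmic conformal field theory these statements are false. The triplet algebra $\mathcal{W}(p)$ is simple, self-dual and $C_2$-cofinite \cite{AM}. It has no vectors of weight one, yet its automorphism group is $PSL_2(\C)$ \cite{ALM}.

Our starting point is a construction of Milas \cite{M}. He tensors the Heisenberg algebra $M(1)_a$ with a space $\Omega$ on which $h(0)$ acts as a Jordan block. For a nilpotent block of size two, the vacuum acquires a partner $\phi$ with $L(-1)\phi=h(-1)\vac$, and the field of $\phi$ is the {\em puncture operator} $\int h(x)\,dx$. We use this construction in two ways. First, it makes sense for any $V$, and it accounts for all extensions of the vacuum module. Second, it can be run backwards. Given a derivation $D$, we build a puncture operator whose logarithm has coefficient $D$, without knowing that a current exists. We then define the current to be its derivative.

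This current need not belong to $V$. For instance, $\mathcal{W}(2)$ is the even part of the algebra of two symplectic fermions $\chi^\pm$. If their zero modes act on an exterior algebra $\Omega$, we get a logarithmic module with vectors $\theta^\pm$ such that $L(-1)\theta^\pm=\chi^\pm$. The three vectors $\chi^i_{-1}\theta^j+\chi^j_{-1}\theta^i$ are not in $\mathcal{W}(2)$, but their zero modes preserve $\mathcal{W}(2)$ and span $\mathfrak{sl}_2$ (cf. \cite{K}).

Our main result (Theorem \ref{main}) shows that this example is typical. Let $V$ be simple, self-dual, $C_2$-cofinite and of CFT type, with a rigid module category. Let $W$ be an ordinary module with no negative integral weights. Then every derivation $V\to W$ is the zero mode of a vector in a module containing $W$, and
$$\{\mbox{derivations}\}/\{\mbox{inner derivations}\}\ \cong\ \Ext^1(V,W)\oplus \Ext^2(V,W).$$
In particular, there is an exact sequence
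$$0\longrightarrow V_1\longrightarrow \Lie\Aut(V)\longrightarrow \Ext^2(V,V)\longrightarrow 0 .$$
For rational $V$ rigidity is a theorem of Huang \cite{H2}, so the two problems above are settled with no extra assumption (Corollary \ref{rational}). In the logarithmic case the sequence agrees with the proposal of Costello, Creutzig and Gaiotto \cite{CCG} that $\Ext^\bullet(V,V)$ is the algebra of bulk local operators, among which are the moment maps of symmetries.

Several other ideas in the proof are borrowed. Dong, Li and Mason \cite{DLM} produced twisted modules by inserting an automorphism of finite order in a trace and applying $\tau\mapsto-1/\tau$. We use an infinitesimal form of their method. Our ``relations'' are essentially one-cycles of chiral homology, which van Ekeren and Heluani \cite{EH} studied on elliptic curves and in the nodal limit. The nonsemisimple case relies on a formula of McRae \cite{Mc1}.

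The paper is arranged as follows. In Section 1 we fix notation. In Section 2 we extend the construction of \cite{M} and relate derivations to extensions. In Sections 3--5 we show that the obstruction to a puncture operator vanishes, first on a torus and then on the sphere. The current is constructed in Section 6, and the main results are in Section 7.

\section{Logarithmic modules and derivations}

We follow the notation of \cite{FHL} and \cite{LL}, and write $T=L(-1)$.

\begin{definition}
{\em A vertex operator algebra $V$ is {\em strongly finite} if it is simple, self-dual, $C_2$-cofinite and of CFT type. It is {\em strongly rational} if it is also rational. A {\em module} is a weak module $M=\coprod_r M_{[r]}$ whose generalized $L(0)$-eigenspaces $M_{[r]}$ are finite-dimensional, with weights in finitely many sets $h+\N$. It is {\em ordinary} if $L(0)$ is semisimple on it.}
\end{definition}

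Thus modules are allowed to be logarithmic. Throughout the paper $V$ is strongly finite, and we use the following facts from \cite{B}, \cite{My}, \cite{H3}. The algebra $V$ is finitely generated, and every finitely generated weak module is a module. Modules are $C_2$-cofinite, have finite length and have rational weights. They form a braided tensor category $\mathcal{C}$ with finitely many simple objects and enough projectives and injectives. All $\Ext$ groups are taken in $\mathcal{C}$. We denote by $-h_0\le 0$ the smallest weight of any module.

We call $V$ {\em rigid} if $\mathcal{C}$ is rigid. This holds for strongly rational algebras \cite{H2} and for $\mathcal{W}(p)$ \cite{TW}. It passes to tensor products, because the module category of a tensor product is the Deligne product of the two categories \cite{Mc2}.

For a vector $w$ in a weak module $W$, define $Y(w,x)=\sum_n w_nx^{-n-1}$ on $V$ by skew-symmetry:
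\begin{equation}\label{skew}
w_nv=\sum_{k\ge0}\frac{(-1)^{n+k+1}}{k!}\,T^kv_{n+k}w .
\end{equation}
Then $V\oplus W$ is a vertex algebra in which $W$ is an ideal with zero products \cite{L1}. For a Laurent series $f$ we put
$$a[f]=\Res_\zeta f(\zeta)Y(a,\zeta),\qquad a[f_z]=\sum_{j\ge0}\frac{f^{(j)}(z)}{j!}\,a_j .$$
The commutator formula reads
\begin{equation}\label{comm}
\bigl[u[g],v[f]\bigr]=\sum_{j\ge 0}(u_jv)\bigl[fg^{(j)}/j!\bigr].
\end{equation}

\begin{definition}
{\em A {\em derivation} is a linear map $D:V\to W$ such that
$$D(u_nv)=(Du)_nv+u_nDv,\qquad u,v\in V,\ n\in\Z .$$
It has {\em degree} $d$ if $DV_k\subset W_{[k+d]}$ for all $k$. It is {\em inner} if $D=w_0$ for some $w\in W$. We denote by $H^1(V,W)$ the space of derivations modulo inner ones. A vector $w$ is a {\em Casimir} if $w_0=0$, and
$$\Cas(W)=\{w\in W: w_0=0\}/TW .$$}
\end{definition}

This is the terminology of \cite{BDK}. In \cite{HQ} and \cite{Q} inner derivations are called zero-mode derivations and are not factored out.

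Since $V$ is finitely generated, a derivation into a module is a finite sum of homogeneous ones. Every derivation kills $\vac$, and so commutes with $T$. Moreover,
\begin{equation}\label{Dom}
(D\omega)_{n+1}=DL(n)-L(n)D .
\end{equation}
In particular $D\omega$ is a Casimir.

Recall from \cite{L1} that $\ker T\subset W$ consists of the vectors $w$ with $v_nw=0$ for all $v$ and all $n\ge0$, and that it is isomorphic to $\Hom_V(V,W)$. By skew-symmetry, $Tw=0$ if and only if $w_n=0$ for all $n\ge0$.

\begin{lemma}\label{cas}
\begin{itemize}
\item[(i)] In every weak module, $\ker T\cap TW=0$.
\item[(ii)] If $w$ is a Casimir, then $(L(0)-1)w\in TW+\ker T$.
\item[(iii)] For every module $W$, $\ \Cas(W)=\Hom_V(V,W)\oplus\Cas(W)_{[1]}$.
\end{itemize}
\end{lemma}
\pf If $T^2y=0$, then $-ny_{n-1}=(Ty)_n=0$ for all $n\ge1$, so $Ty=0$. This proves (i). By (\ref{skew}),
\begin{equation}\label{w0om}
w_0\omega=T\Bigl((L(0)-1)w-\tfrac12TL(1)w+\tfrac16T^2L(2)w-\cdots\Bigr),
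\end{equation}
which gives (ii). The subspace $TW+\ker T$ is $L(0)$-stable, and $L(0)-1$ is invertible on $W_{[r]}$ for $r\neq1$. Thus (iii) follows from (i) and (ii). \epfv

\begin{lemma}\label{parts}
Let $\Phi(w;z)$ be linear in $w\in W$ and holomorphic in $z$, with $\Phi(Tw;z)=\partial_z\Phi(w;z)$. Let $v\in V$, $b\in W$, and let $f,g$ be holomorphic. Then
$$f\,\Phi(b[g_z]v;z)+g\,\Phi(v[f_z]b;z)$$
is the derivative of a finite sum of terms $f^{(i)}g^{(j)}\Phi(w_{ij};z)$, where the vectors $w_{ij}$ depend only on $v$ and $b$.
\end{lemma}
\pf By (\ref{skew}) the first summand is
$$\sum_{j,k\ge0}\frac{(-1)^{j+k+1}}{j!\,k!}\,fg^{(j)}\,\partial_z^k\Phi(v_{j+k}b;z).$$
Move the derivatives to $fg^{(j)}$, and use
$$\sum_{j+k=m}\frac{(-1)^j}{j!\,k!}\,\partial_z^k(fg^{(j)})=\frac{f^{(m)}g}{m!}.$$
The result cancels the second summand. \epfv

\section{Puncture operators and extensions of the vacuum module}

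For $V=W=M(1)_a$ and $y=h(-1)\vac$, the module built in the next proof is the module $M(1)_a\otimes\Omega$ of \cite{M}.

\begin{proposition}\label{puncture}
Given an extension $0\to W\to E\to V\to0$, choose a lift $\phi\in E_{[0]}$ of $\vac$. Then $E\mapsto T\phi$ is a natural isomorphism
$$\Ext^1(V,W)\cong\Cas(W)_{[1]} .$$
\end{proposition}
\pf The vector $T\phi$ lies in $W$ and has vanishing zero mode. Its class modulo $TW$ does not depend on $\phi$, and the resulting map is linear and natural in $W$. If $T\phi\in TW$, we can choose $\phi$ with $T\phi=0$, and the extension splits. So the map is injective.

Let $y\in W_{[1]}$ be a Casimir. On $V\oplus W$ consider
$$\Delta(x)=1+\Res_\zeta\log(1+\zeta/x)\,Y(y,\zeta)=1+\sum_{n\ge1}\frac{(-1)^{n-1}}{n}\,y_nx^{-n}.$$
The commutator formula, together with $y_0=0$ and $y_my_n=0$, gives
$$\Delta(x)\vac=\vac,\qquad [T,\Delta(x)]=-\frac{d}{dx}\Delta(x),$$
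$$\Delta(x)Y(a,x_0)=Y(\Delta(x+x_0)a,x_0)\Delta(x).$$
By \cite[Proposition 2.1]{L2}, these identities imply that $v\mapsto Y(\Delta(x)v,x)$ is a new $V$-module structure on $V\oplus W$. It is an extension of $V$ by $W$. In it, $L(-1)\vac$ is the coefficient of $x^{-1}$ in $e^{xT}\Delta(x)\omega$. Modulo $TW$ this is $y_1\omega\equiv L(0)y\equiv y$, by Lemma \ref{cas}(ii). \epfv

\begin{definition}
{\em A derivation $D:V\to W$ is a {\em screening operator} if $D=J_0$ for a vector $J$ in some weak module containing $W$.}
\end{definition}

\begin{proposition}\label{ext}
Let $W$ be a module.
\begin{itemize}
\item[(i)] The classes of screening operators form a subspace of $H^1(V,W)$ isomorphic to $\Ext^1(V,W)\oplus\Ext^2(V,W)$. The summands have degree $-1$ and $0$, respectively.
\item[(ii)] Every derivation of degree $d\ne0$ is a screening operator.
\end{itemize}
\end{proposition}
\pf Embed $W$ in an injective module $I$ and let $Q=I/W$. If $D=J_0$ is a screening operator, the inclusion $W\to I$ extends to the module generated by $W$ and $J$. So we may take $J\in I$. For $J\in I$, the operator $J_0$ has values in $W$ exactly when the image of $J$ in $Q$ is a Casimir. It is an inner derivation into $W$ exactly when $J$ differs from a Casimir of $I$ by a vector in $W$. Hence the subspace in (i) is the cokernel of $\Cas(I)\to\Cas(Q)$. By Lemma \ref{cas} and Proposition \ref{puncture},
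$$\Cas(I)=\Hom_V(V,I),\qquad \Cas(Q)=\Hom_V(V,Q)\oplus\Ext^1(V,Q).$$
Now (i) follows from the long exact sequence of $\Ext$ groups.

For (ii), the description of $\Cas(I)$ gives $D\omega\in Ty+\ker T$ for some $y\in I$. Let $\nu$ be the nilpotent part of $L(0)$, which is a module endomorphism of $I$. Formula (\ref{Dom}) with $n=0$ says that $y_0=(d+\nu)D$. Thus $D=((d+\nu)^{-1}y)_0$. \epfv

\section{A derivation inside a trace}

In Sections 3--6 we fix a derivation $D:V\to W$ with $D\omega=0$, and assume that $D(V)$ generates $W$. By (\ref{Dom}), $D$ commutes with every $L(n)$. So $W$ and its contragredient $W'$ are ordinary modules with integral weights.

The symmetries of intertwining operators \cite{FHL} and the isomorphism $V\cong V'$ turn the module structure of $W$ into an intertwining operator $\Y^+$ of type $\binom{V}{W\ W'}$. It involves only integral powers of $x$, and it does not vanish on $W_1\otimes W'$ for any nonzero submodule $W_1\subset W$. Let $\Y^-(w',x)w=e^{xT}\Y^+(w,-x)w'$.

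We write $t=e^z$, $q=e^{2\pi i\tau}$ and $\Lambda_\tau=2\pi i(\Z+\Z\tau)$. Let
$$\A=\C[t,t^{-1},(t-1)^{-1}],$$
and let $\A_n\subset\A$ consist of the functions vanishing to order at least $n$ at both $t=0$ and $t=\infty$. In Sections 3--5, $v[g]$ for $g\in\A$ refers to the Laurent expansion of $g$ at $z=0$, and derivatives are taken in $z$.

Let $\U=\exp(\sum_{n>0}a_nL(n))$ be the operator of the coordinate change $e^z-1$ (see \cite{Z}, \cite{H1}). For every intertwining operator with integral powers,
\begin{equation}\label{coord}
\U\,\Y(a,z)\,\U^{-1}=\Y(t^{L(0)}\U a,t-1).
\end{equation}
Put $\Y_c(a,z)=\Y(t^{L(0)}\U a,t)$, and expand $Y_c(a,z)=\sum_n a(n)t^{-n}$ for $a\in V\oplus W$. The operator $a(n)$ lowers weights by $n$. Since $D$ commutes with $\U$ and $L(0)$,
\begin{equation}\label{Dmode}
D\circ v(n)-v(n)\circ D=(Dv)(n).
\end{equation}
If $g\in\A$ has the expansion $\sum c_nt^n$ at $t=0$ and $\sum c'_nt^n$ at $t=\infty$, the Jacobi identity gives
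\begin{equation}\label{jac}
\Y_c(v[g]a,0)=\sum_n c'_n\,v(n)\Y_c(a,0)-\sum_nc_n\,\Y_c(a,0)v(n).
\end{equation}

Now consider the trace functions
\begin{align*}
Z_M(v,\tau)&=\tr_M v(0)q^{L(0)-c/24},\\
F(w,w';z,\tau)&=\tr_V\Y^-_c(w',0)Y_c(w,z)q^{L(0)-c/24},
\end{align*}
and their modular transforms
\begin{align*}
SZ_M(v,\tau)&=Z_M(\tau^{-L(0)}v,-1/\tau),\\
SF(w,w';z,\tau)&=F(\tau^{-L(0)}w,\tau^{-L(0)}w';z/\tau,-1/\tau).
\end{align*}
The next theorem is due to Zhu \cite{Z} and Huang \cite{H1} in the rational case. In general, (i) is due to Miyamoto \cite{My} (see also \cite{GZ}), (ii) to Fiordalisi \cite{F}, and (iii) to Huang \cite{H5}. Of a pseudo-trace $\tr^\varphi$ we only use that it is linear, that it is computed on each weight space separately, and that $\tr^\varphi AB=\tr^\varphi BA$ for modes $A,B$ between two weight spaces.

\begin{theorem}\label{modular}
\begin{itemize}
\item[(i)] The series $Z_M$ converges for $|q|<1$. There is a module $M^S$ with a pseudo-trace $\tr^\varphi$ such that
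$$SZ_V(v,\tau)=\tr^\varphi_{M^S}v(0)q^{L(0)-c/24}.$$
\item[(ii)] The series $F$ converges absolutely for $|q|<|t|<1$, and extends to a multivalued holomorphic function on $\{z\notin\Lambda_\tau\}$. For small $z\neq0$ it equals the convergent series $Z_V(\Y^+(w,z)w',\tau)$.
\item[(iii)] For $|q|<|t|<1$, the function $SF$ is a finite sum of absolutely convergent pseudo-traces of operators $\Y^1_c(w',0)\Y^2_c(w,z)q^{L(0)-c/24}$, where $\Y^1$ and $\Y^2$ are logarithmic intertwining operators.
\end{itemize}
\end{theorem}

Here and below, $SF$ is the branch that equals $SZ_V(\Y^+(w,z)w',\tau)$ near $z=0$. Let $\ell$ be the line $\mathbb{R}-\pi i$. If $\tau=i\eta$ with $\eta>0$, then $\ell/\tau$ lies in the region where the series $F(\cdot,\cdot;\cdot,-1/\tau)$ converges. That series is a function of $t$, so $SF$ has period $2\pi\eta$ along $\ell$. We denote by $\ell_\eta$ the segment $\{s-\pi i:|s|\le\pi\eta\}$.

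Let $R=\C[E_4,E_6]$ be the ring of modular forms, and let $\OO\supset R$ be the ring of convergent power series in $q$. Let $\mathcal{E}$ be the free $R$-module with basis $1,\wp,\wp',\wp'',\dots$, where $\wp$ is the Weierstrass function of $\Lambda_\tau$. Consider the $R$-linear map
$$\delta:V\otimes\mathcal{E}\otimes W'\longrightarrow W'\otimes R,\qquad v\otimes f\otimes w'\mapsto v[f]w',$$
and its extension of scalars $\delta_\OO$.

\begin{proposition}\label{torus}
Let $\xi=\sum_iv_i\otimes f_i\otimes w'_i$ lie in the kernel of $\delta_\OO$. Then for $\tau=i\eta$ and all large $\eta$,
$$\sum_i\int_{\ell_\eta}f_i(z,\tau)\,SF(Dv_i,w'_i;z,\tau)\,dz=0 .$$
\end{proposition}
\pf Define formal series in $q$ by
$$\Theta(w')=\tr_V\Y^-_c(w',0)\,D\,q^{L(0)}.$$
We claim that for $f\in\mathcal{E}$,
\begin{equation}\label{rec}
\Theta(v[f]w')=\frac{q^{c/24}}{2\pi i}\int_{z_0}^{z_0+2\pi i}f(z,\tau)F(Dv,w';z,\tau)\,dz,\qquad |q|<|e^{z_0}|<1 .
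\end{equation}
This is a variant of Zhu's recursion. The coefficients of the $q$-expansion of $f$ lie in $\A$. Expanding them at $t=0$ gives the Laurent series $\sum c_n(q)t^n$ of $f$ on $|q|<|t|<1$. Since $f$ is elliptic, expanding them at $t=\infty$ gives $\sum c_n(q)q^nt^n$. Put
$$\alpha_n=\tr_V\Y^-_c(w',0)\,v(n)\,D\,q^{L(0)},\qquad \beta_n=\tr_V\Y^-_c(w',0)\,(Dv)(n)\,q^{L(0)}.$$
By cyclicity of the trace and (\ref{Dmode}),
$$\tr_Vv(n)\Y^-_c(w',0)\,D\,q^{L(0)}=q^{-n}(\alpha_n+\beta_n).$$
Therefore (\ref{jac}) yields
$$\Theta(v[f]w')=\sum_nc_n(\alpha_n+\beta_n)-\sum_nc_n\alpha_n=\sum_nc_n\beta_n .$$
The sums converge $q$-adically, because $\alpha_n,\beta_n=O(q^{n-h_0})$ for $n>0$ and $c_n=O(q^{-n})$ for $n<0$. Since $q^{c/24}F(Dv,w';z,\tau)=\sum\beta_nt^{-n}$, this proves (\ref{rec}).

Give $E_k$ weight $k$ and $\wp^{(j)}$ weight $j+2$. Then $\delta$ is homogeneous. Suppose first that $\xi$ is a homogeneous element of $\ker\delta$. By (\ref{rec}), the sum of the integrals of $f_iF(Dv_i,w'_i)$ from $z_0$ to $z_0+2\pi i$ has zero $q$-expansion. So it vanishes for every $\tau$. An element $f\in\mathcal{E}$ of weight $k$ satisfies $f(z/\tau,-1/\tau)=\tau^kf(z,\tau)$, and $D$ preserves weights. Hence the substitution $(z,\tau)\mapsto(z/\tau,-1/\tau)$ gives the assertion, multiplied by a power of $\tau$.

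In general, the fraction field of $R$ is a subfield of that of $\OO$. So a nonzero $\OO$-multiple of $\xi$ is an $\OO$-linear combination of homogeneous elements of $\ker\delta$. \epfv

\section{Periods on the cylinder}

We now let $\eta\to\infty$. By a {\em matrix coefficient} we mean a functional on $V$ of the form
$$\psi(v)=\theta\bigl(v(0)|_{M_{[r]}}\bigr),$$
where $M$ is a module and $\theta$ is linear. We attach to it the Laurent series
$$F_\psi(w,w';z)=\psi(\Y^+(w,z)w').$$
By Theorem \ref{modular}(i), there are matrix coefficients $\psi_{b,r}$ with
$$q^{c/24}SZ_V(v,\tau)=\sum_{b\ge0}\sum_{r\ge-h_0}\tau^bq^r\psi_{b,r}(v),$$
and only finitely many $b$ occur.

\begin{lemma}\label{expansion}
Fix $w,w'$, and write $F_{b,r}(z)=F_{\psi_{b,r}}(w,w';z)$. Each $F_{b,r}$ is the expansion of a holomorphic function on $\{z\ne0,\ |{\rm Im}\,z|<2\pi\}$. There is a constant $A$ such that, at $z=s-\pi i$,
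$$F_{b,r}(z)=O\bigl((1+|s|)^Ae^{(r+h_0)|s|}\bigr).$$
Moreover, for every $m\ge-h_0$, uniformly on $\ell_\eta$ as $\tau=i\eta\to i\infty$,
\begin{equation}\label{asym}
q^{c/24}SF(w,w';z,\tau)=\sum_b\sum_{r<m}\tau^bq^rF_{b,r}(z)+O\bigl(\eta^Aq^me^{(m+h_0)|s|}\bigr).
\end{equation}
\end{lemma}
\pf Let $G=q^{c/24}SF$. By Theorem \ref{modular}(iii), on $|q|<|t|<1$ the function $G$ is a finite sum of terms
\begin{equation}\label{terms}
z^a\tau^b\,t^\alpha(q/t)^\beta H(t,q/t),\qquad \alpha,\beta\ge-h_0,
\end{equation}
with $H$ holomorphic on the unit bidisc.

Let $B=\{z\ne0,\ |{\rm Re}\,z|<C,\ |{\rm Im}\,z|<2\pi\}$, with $C$ arbitrary. For large ${\rm Im}\,\tau$, the function $G$ is holomorphic on $B$. It is single-valued there, because it is single-valued near $z=0$. By (\ref{terms}), a nonzero polynomial in the shift $\tau\mapsto\tau+1$ annihilates $G$ for ${\rm Re}\,z<0$, and hence on all of $B$. Thus $G$ is a finite sum $\sum\tau^bq^\rho G_{b,\rho}(z,q)$, where the $\rho$ are distinct modulo $\Z$ and $G_{b,\rho}$ is holomorphic for $z\in B$ and small $q\ne0$. The coefficients of $q^r$ with $r<-h_0$ vanish for ${\rm Re}\,z<0$, and so they vanish on $B$. Comparing Laurent series at $z=0$, we see that the coefficient of $\tau^bq^r$ is $F_{b,r}$. This proves the first statement, and (\ref{asym}) for bounded $s$.

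For $-\pi\eta\le s\le-1$ we have $|t|\le e^{-1}$ and $|q/t|\le q^{1/2}$. Both estimates then follow from (\ref{terms}) by Taylor's formula in $q/t$. For $1\le s\le\pi\eta$ we first use periodicity to replace $z$ by $z+2\pi i\tau$. The terms (\ref{terms}) become
$$(z+2\pi i\tau)^a\tau^b\,(qt)^\alpha t^{-\beta}H(qt,1/t),$$
and we apply Taylor's formula in $qt$. In both ranges the coefficients are the $F_{b,r}$, by uniqueness of asymptotic expansions at fixed $z$. \epfv

\begin{definition}
{\em A {\em relation} is a finite sum $\xi=\sum_iv_i\otimes f_i\otimes w'_i$, with $v_i\in V$ homogeneous, $f_i\in\A$ and $w'_i\in W'$, such that $\sum_iv_i[f_i]w'_i=0$. For a function $N:\N\to\N$, it is {\em $N$-divisible} if $f_i\in\A_{N(\wt v_i)}$ for all $i$. A matrix coefficient $\psi$ is {\em exact} if the following two conditions hold.
\begin{itemize}
\item[(a)] Each $F_\psi(w,w';z)$ is holomorphic on $\{z\ne0,\ |{\rm Im}\,z|<2\pi\}$ and is $O(e^{\kappa|z|})$ on $\ell$, with $\kappa$ independent of $w$ and $w'$.
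\item[(b)] There is a function $N>\kappa$ such that for every $N$-divisible relation,
$$\Per_\psi(\xi):=\sum_i\int_\ell f_i(z)F_\psi(Dv_i,w'_i;z)\,dz=0 .$$
\end{itemize}}
\end{definition}

Clearly, (a) and (b) are preserved under linear combinations.

\begin{proposition}\label{exact}
Every $\psi_{b,r}$ is exact.
\end{proposition}
\pf Condition (a) is part of Lemma \ref{expansion}. The vector $v[\wp]w'$ equals $v_{-2}w'$ plus terms of lower weight in $W'$, and $W'$ is $C_2$-cofinite. So the cokernel of $\delta_\OO$ is finitely generated over the discrete valuation ring $\OO$. Choose $k$ such that $q^k$ kills its torsion.

Fix $m>-h_0$ and an integer $n>2(m+h_0)+k$. Let $\xi$ be a relation with all $f_i\in\A_n$. The function
$$\tilde f_i(z)=\sum_{j\in\Z}f_i(z+2\pi ij\tau)$$
is elliptic, has poles only on $\Lambda_\tau$, and has the same principal part at $z=0$ as $f_i$. The Taylor coefficients of $\tilde f_i-f_i$ at $z=0$ lie in $q^n\OO$. Hence $\tilde f_i\in\mathcal{E}\otimes_R\OO$, and $\tilde\xi=\sum v_i\otimes\tilde f_i\otimes w'_i$ satisfies $\delta_\OO\tilde\xi=q^na$ for some $a\in W'\otimes\OO$. The class of $a$ in the cokernel is torsion, so $q^ka=\delta_\OO\xi'$ for some $\xi'$. We apply Proposition \ref{torus} to $\tilde\xi-q^{n-k}\xi'$.

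On $\ell_\eta$ the functions occurring in $\xi'$ are bounded uniformly in $\eta$, and $\tilde f_i-f_i=O(q^{n/2})$. Also $q^{c/24}SF=O(\eta^Aq^{-h_0})$ there, by (\ref{asym}). So, up to an error $O(\eta^{A+1}q^m)$, we may drop $\xi'$ and replace $\tilde f_i$ by $f_i$. Since $f_i=O(e^{-n|s|})$, the remainder in (\ref{asym}) contributes $O(\eta^Aq^m)$. The integral of $q^rf_iF_{b,r}$ over $\ell\setminus\ell_\eta$ is $O(\eta^Aq^{(n+r-h_0)/2})$, and $(n+r-h_0)/2>m$. Altogether, for some $A'$,
$$\sum_b\sum_{r<m}(i\eta)^bq^r\Per_{\psi_{b,r}}(\xi)=O(\eta^{A'}q^m).$$
This sum is finite, so each of its coefficients is zero. \epfv

\begin{lemma}\label{ideal}
If $\psi(v)=\theta(v(0)|_{M_{[r]}})$ is exact and $u\in V$, then the functional $\psi^u(v)=\theta(u(0)v(0)|_{M_{[r]}})$ is exact.
\end{lemma}
\pf We may assume that $u$ is homogeneous. Fix $n>r+h_0$. By (\ref{jac}),
\begin{equation}\label{kill}
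\psi\circ v[f]=0\qquad\mbox{for all }v\in V,\ f\in\A_n .
\end{equation}
Choose $g\in\A$ with $g=O(t^n)$ at $0$ and $g=1+O(t^{-n})$ at $\infty$. Then (\ref{jac}) also gives $\psi^u=\psi\circ u[g]$. For any $u$ and $g$, the commutator formula for $\Y^+$ yields
\begin{equation}\label{ward}
F_{\psi\circ u[g]}(w,w';z)=F_\psi(u[g_z]w,w';z)+F_\psi(w,u[g]w';z).
\end{equation}
This proves (a) for $\psi^u$.

Let $N$ be as in (b) for $\psi$. Let $N'(k)$ be the maximum of $n$ and of the $N(j)$ with $j\le k+\wt u$, and let $\xi$ be an $N'$-divisible relation. By (\ref{comm}),
$$\xi^u=\sum_iv_i\otimes f_i\otimes u[g]w'_i+\sum_{i,j}u_jv_i\otimes\frac{f_ig^{(j)}}{j!}\otimes w'_i$$
is a relation, and it is $N$-divisible. The derivation property and (\ref{ward}) give
$$0=\Per_\psi(\xi^u)=\Per_{\psi^u}(\xi)+\sum_i\int_\ell f_i\,F_\psi((Du)[g_z]v_i,w'_i;z)\,dz .$$
Apply Lemma \ref{parts} to the last sum. There are no boundary terms, because $N'>\kappa$. Using (\ref{kill}) and (\ref{ward}) we obtain
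$$-\sum_i\int_\ell g\,F_\psi(v_i[(f_i)_z]Du,w'_i;z)\,dz=\int_\ell g\,F_\psi\Bigl(Du,\sum_iv_i[f_i]w'_i;z\Bigr)dz=0 .$$
Thus $\Per_{\psi^u}(\xi)=0$. \epfv

\section{The vacuum matrix coefficient}

Let $\vac'$ be the projection of $V$ onto $V_0=\C\vac$, and let
$$\psi_0(v)=\langle\vac',v(0)\vac\rangle .$$
In this section $V$ is rigid, and we prove that $\psi_0$ is exact. The letter $L$ runs over the simple modules.

\begin{lemma}\label{density}
\begin{itemize}
\item[(i)] Let $M$ be a module. If an endomorphism of $M_{[r]}$ is a product of modes, or comes from a natural endomorphism of the identity functor of $\mathcal{C}$, then it equals $u(0)$ for some $u\in V$.
\item[(ii)] Every family of linear maps $L_{[r]}\to L_{[r-n]}$ is given by a single mode $u(n)$.
\end{itemize}
\end{lemma}
\pf The submodule generated by a vector $x$ is spanned by the vectors $u(n)x$ \cite[Proposition 4.5.6]{LL}. For (i), let $x$ be a basis of $M_{[r]}$, viewed as one vector in a direct sum of copies of $M$. The given operator preserves the submodule generated by $x$. For (ii), form $x$ in the same way from bases of all the $L_{[r]}$. It generates the whole semisimple direct sum. \epfv

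We need two results from the literature. By \cite[Main Theorem 1]{Mc1}, $\mathcal{C}$ is a factorizable finite ribbon category. For a module $M$, let $h_M$ be the open Hopf link operator. It is the natural endomorphism of the identity functor that acts on $X$ as the partial trace over $M$ of the double braiding of $X$ and $M$. The orientation conventions will not matter.

\begin{theorem}\label{cited}
\begin{itemize}
\item[(i)] {\em (\cite{Mc1})} For every module $M$,
$$SZ_M(v,\tau)=\tr^\varphi_{M^S}h_M\,v(0)q^{L(0)-c/24}.$$
\item[(ii)] {\em (\cite{GR})} The projective objects of $\mathcal{C}$ carry a modified trace. That is, there are functionals ${\sf t}_Q$ on $\End(Q)$ that are cyclic and compatible with partial traces. The pairings $(f,g)\mapsto{\sf t}_Q(fg)$ on $\Hom(Q_1,Q)\times\Hom(Q,Q_1)$ are nondegenerate.
\end{itemize}
\end{theorem}

The next lemma is a vertex algebraic counterpart of results on characters of projective objects in \cite{GR}.

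\begin{lemma}\label{proj}
If $P$ is projective, then $SZ_P$ is a linear combination of the $Z_L$.
\end{lemma}
\pf Let $Q$ be an indecomposable projective and $e\in\End(Q)$ nilpotent. Taking the two partial traces on $Q\boxtimes P$ gives ${\sf t}_Q(h_Pe)={\sf t}_P(e')$, where $e'$ is the partial trace over $Q$ of the double braiding composed with $e$. Partial traces are additive along the filtration of $Q$ by the kernels of the powers of $e$. So $e'=0$. Now let $f:Q_1\to Q$ map a projective module onto $\rad Q$. Then $fg$ is nilpotent for every $g:Q\to Q_1$, and nondegeneracy gives $h_Pf=0$. Passing to projective covers, we see that $h_P$ kills the radical of every module.

The nilpotent part of $L(0)$ maps $M^S$ into its radical. So does $v(0)$ on $M^S_{[r]}$, if $v(0)$ vanishes on every $L_{[r]}$. Hence $SZ_P$ involves no powers of $\tau$, and by Lemma \ref{density} its coefficient of $q^{r-c/24}$ is a trace on $\prod_L\End(L_{[r]})$. Write this coefficient as $\sum_La_{L,r}\tr_{L_{[r]}}$.

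Suppose that $L_{[r]}$ and $L_{[r']}$ are nonzero. By Lemma \ref{density}, choose modes $A$ and $B$ going back and forth between these weights such that $\tr_{L_{[r]}}AB=1$, and such that both vanish in these weights on the other simple modules. Then $\tr^\varphi h_PAB=\tr^\varphi h_PBA$ says that $a_{L,r}=a_{L,r'}$. \epfv

\begin{proposition}\label{vacuum}
The matrix coefficient $\psi_0$ is exact.
\end{proposition}
\pf On each weight space of $M^S$, the operator $h_L$ is a zero mode. By Proposition \ref{exact}, Lemma \ref{ideal} and Theorem \ref{cited}(i), all coefficients of $SZ_L$ are exact. Let $P$ be the projective cover of $V$. By Lemma \ref{proj}, all coefficients of
$$S^2Z_P(v,\tau)=Z_P((-1)^{L(0)}v,\tau)=Z_{P'}(v,\tau)$$
are exact. In particular, $\sum_L[P':L]\tr_{L_{[0]}}v(0)$ is exact, and $[P':V]\ne0$. Choose $u$ such that $u(0)$ is the identity on $V_0$ and vanishes on $L_{[0]}$ for $L\not\cong V$. Now apply Lemma \ref{ideal} again. \epfv

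\begin{remark}
{\em For rational $V$ one can skip Theorem \ref{cited} and Lemma \ref{proj}. In that case $SZ_V=\sum_LS_{VL}Z_L$ by \cite{Z}, and $S_{VV}\ne0$ by \cite{H2}.}
\end{remark}

\section{The current: The proof of existence}

In this section we work in the coordinate $t$, and derivatives are taken in $t$. For $f\in\A$, $w\in W$ and $w'\in W'$ let
$$v\{f\}w'=\Res_{t=1}f(t)Y(v,t-1)w',\qquad \langle w,w'\rangle_t=\langle\vac',\Y^-(w',1)e^{tT}w\rangle .$$
The second expression is a rational function of $t$ whose only finite pole is at $t=1$. At infinity it is $O(t^{2h_0})$. Clearly $\langle Tw,w'\rangle_t=\partial_t\langle w,w'\rangle_t$. All integrals below run along the negative real axis, from $0$ to $-\infty$.

\begin{lemma}\label{lambda}
Let $V$ be rigid. There are a function $N$ and a linear functional $\lambda$ on $W'$ such that
$$\lambda(v\{f\}w')=\int f(t)\langle Dv,w'\rangle_t\,dt$$
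for all homogeneous $v$, all $f\in\A_{N(\wt v)}$ and all $w'$.
\end{lemma}
\pf By (\ref{coord}) and associativity,
$$v\{f\}w'=\U\,(\U^{-1}v)[t^{1-\wt v}f]\,\U^{-1}w',$$
$$f\,\langle Dv,w'\rangle_t\,dt=t^{1-\wt v}f\,F_{\psi_0}(D\U^{-1}v,\U^{-1}w';z)\,dz,$$
where the square bracket is the one of Section 3. The operator $\U^{-1}$ does not raise weights. So for a large enough function $N$, Proposition \ref{vacuum} shows that the integrals satisfy every linear relation among the vectors $v\{f\}w'$. They define a functional on the span of these vectors, and we extend it to $W'$ arbitrarily. \epfv

If $D=J_0$, one can take for $\lambda$ a regularization of $\int\langle J,\cdot\rangle_t\,dt$. Thus $\lambda$ is the puncture operator of $D$, and it remains to differentiate it with respect to the endpoint $t=0$.

Let $\mathcal{D}$ be the space of functionals $\mu$ on $W'$ with the following property: for every $u\in V$ there is $n$ such that $\mu\circ u\{g\}=0$ for all $g\in\A_n$. Equivalently, $\mu(Y(u,t-1)w')$ is the expansion of a function in $\A$ whose pole orders at $0$ and $\infty$ are bounded independently of $w'$. Define $(Y(u,t)\mu)(w')$ to be the expansion of this function at $t=0$.

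Then $\mathcal{D}$ is a weak $V$-module. Up to a M\"obius transformation it is Li's regular representation \cite{L3}, and we recall the argument. For large $k$ and $n$, the series
$$(t_1t_2)^n(t_1-t_2)^k\mu\bigl(Y(u,t_1-1)Y(v,t_2-1)w'\bigr)$$
does not change when the two operators are interchanged. It is therefore a Laurent polynomial in $t_1-1$ and $t_2-1$, with degrees bounded above independently of $w'$. Expanding it at the origin gives weak commutativity on $\mathcal{D}$, and substituting $t_1=t_2+x$ gives weak associativity.

By the residue theorem, if $g\in\A$ vanishes at $\infty$ to sufficiently high order, then
\begin{equation}\label{residue}
\mu\circ u\{g\}=-\Res_{t=0}g(t)Y(u,t)\mu .
\end{equation}
By the Jacobi identity, $w\mapsto\langle w,\cdot\rangle_0$ is a module map $W\to\mathcal{D}$. Since $\vac'$ generates $V'$, the operator $\Y^-$ vanishes on its kernel. So the map is injective, and we regard $W$ as a submodule of $\mathcal{D}$.

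Let $\A^+$ consist of the $f\in\A$ that are regular at $0$ and are $O(t^{-2h_0-2})$ at $\infty$. The Jacobi identity also gives
\begin{equation}\label{ward0}
\langle w,u\{g\}w'\rangle_t=-\langle u[g_t]w,w'\rangle_t,\qquad g\in\A^+ .
\end{equation}

\begin{theorem}\label{noether}
Let $V$ be strongly finite and rigid. Every derivation $D$ from $V$ to a module such that $D\omega=0$ is a screening operator.
\end{theorem}
\pf By forming a pushout, we may assume that the module is the module $W$ generated by $D(V)$. For $v\in V$ and $f\in\A^+$, define a functional on $W'$ by
$$\beta(v,f)=\lambda\circ v\{f\}-\int f\,\langle Dv,\cdot\rangle_t\,dt .$$
By Lemma \ref{lambda}, it is zero if $f\in\A_n$ with $n$ large in terms of $v$. From (\ref{comm}), (\ref{ward0}) and the derivation property we get, for $f,g\in\A^+$,
\begin{multline}\label{cocycle}
\beta(v,f)\circ u\{g\}-\beta(u,g)\circ v\{f\}+\sum_{j\ge0}\beta\bigl(u_jv,fg^{(j)}/j!\bigr)\\
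=-\int\Bigl(f\,\langle(Du)[g_t]v,\cdot\rangle_t+g\,\langle v[f_t]Du,\cdot\rangle_t\Bigr)dt .
\end{multline}
Take $g\in\A_n$ with $n$ large in terms of $u$ and $v$. Then the right-hand side vanishes by Lemma \ref{parts}, and so do all terms on the left except the first. Therefore $\beta(v,f)\in\mathcal{D}$.

For $n\ge0$, let $\beta_n(v)=\beta(v,f)$, where $f$ agrees with $t^n$ at $0$ and with $0$ at $\infty$ to sufficiently high order. This does not depend on the choice of $f$, and $\beta_n(v)=0$ for large $n$. Define
$$J=\beta_0(\omega)\in\mathcal{D}.$$
In (\ref{cocycle}) take $u=\omega$, take $f$ as above, and let $g$ agree with $1$ at $0$ and with $0$ at $\infty$ to high order. The right-hand side is zero because $D\omega=0$, and the terms with $j>0$ vanish. By (\ref{residue}) we are left with
$$-T\beta_n(v)+v_nJ+\beta_n(Tv)=0 .$$
Since $(Tv)\{f\}=-v\{f'\}$, integration by parts gives $\beta(Tv,f)=-\beta(v,f')+f(0)Dv$. Hence
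$$v_nJ=T\beta_n(v)+n\beta_{n-1}(v)-\delta_{n,0}Dv .$$
We substitute this in (\ref{skew}). The terms with $\beta$ cancel in pairs, and
$$J_0v=\sum_{n\ge0}\frac{(-1)^{n+1}}{n!}\,T^nv_nJ=Dv .$$
\epfv

\section{First cohomology and automorphism groups}

To remove the assumption $D\omega=0$ we use Proposition \ref{puncture} once more, together with the algebra $M(1)_a$ for $a=\frac12$.

\begin{theorem}\label{main}
Let $V$ be strongly finite and rigid, and let $W$ be an ordinary module with no negative integral weights. Then every derivation $V\to W$ is a screening operator, and
$$H^1(V,W)\cong\Ext^1(V,W)\oplus\Ext^2(V,W).$$
The summands have degree $-1$ and $0$, respectively.
\end{theorem}
\pf By Proposition \ref{ext}, it suffices to show that a derivation $D$ of degree zero is a screening operator. We may assume that all weights of $W$ lie in $\N$.

By Lemma \ref{cas}, $D\omega=Ty$ with $y\in W_{[1]}$. Since $D$ commutes with $L(0)$, formula (\ref{Dom}) shows that $y$ is a Casimir. Applying $D$ to $\omega_3\omega=\frac c2\vac$ gives $2L(2)Ty=0$, that is, $L(1)y=0$. By Proposition \ref{puncture}, there are an extension $E$ of $V$ by $W$ and a vector $\phi\in E_{[0]}$ with $T\phi=y$. As $E$ has no negative weights, $L(n)\phi=0$ for $n>0$, and $2L(0)\phi=L(1)y=0$. Thus $\phi$ is a primary vector of weight zero with $T^2\phi=D\omega$.

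Let $U=\mathcal{W}(2)$. It is a subalgebra of a rank one lattice algebra $V_\Gamma$ whose conformal vector is that of $M(1)_{1/2}$, namely $\frac12h(-1)^2\vac+\frac12h(-2)\vac$ \cite{AM}. The vector $j=-h(-1)\vac\in V_\Gamma$ has weight one and satisfies $L(1)j=\vac$. The algebra $V\otimes U$ is strongly finite and rigid. Consider the derivation
$$\hat D:V\otimes U\longrightarrow E\otimes V_\Gamma,\qquad \hat D=D\otimes1+2(\phi\otimes j)_0 .$$
By (\ref{w0om}), the operator $(\phi\otimes j)_0$ sends the conformal vector of $V\otimes U$ to $-\frac12T^2\phi\otimes\vac$. So $\hat D$ kills this conformal vector. By Theorem \ref{noether}, $D\otimes1=J_0$ for a vector $J$ in a weak $V\otimes U$-module $X$ containing $E\otimes V_\Gamma$.

Let $T_U$ be the operator $L(-1)$ of $U$. Then $X/T_UX$ is a weak $V$-module, on which the operators $L(-1)$ of $V$ and of $V\otimes U$ agree. The submodule $W\otimes\vac$ is killed by $T_U$, so it embeds in $X/T_UX$ by Lemma \ref{cas}(i) for $U$. By (\ref{skew}), $D$ is the zero mode of the image of $J$. \epfv

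Automorphisms of $V$ are required to fix $\omega$. The Lie algebra of the algebraic group $\Aut(V)$ then consists of the derivations $D:V\to V$ with $D\omega=0$. Indeed, each of these preserves the finite-dimensional spaces $V_n$, and so can be exponentiated.

\begin{corollary}\label{aut}
Let $V$ be strongly finite and rigid. There is an exact sequence
$$0\longrightarrow V_1\longrightarrow\Lie\Aut(V)\longrightarrow\Ext^2(V,V)\longrightarrow0 .$$
In particular, $\Aut(V)$ is finite if and only if $V_1=0$ and $\Ext^2(V,V)=0$.
\end{corollary}
\pf The unit object of a finite tensor category over $\C$ has no self-extensions \cite{EO}. Since $TV_0=0$, Proposition \ref{puncture} shows that $V_1$ contains no nonzero Casimir. So $J\mapsto J_0$ is injective on $V_1$. In the previous proof we saw that a derivation $V\to V$ of degree zero has $D\omega=Ty$, with $y\in V_1$ a Casimir. Hence $\Lie\Aut(V)$ is the space of all derivations of degree zero. Now apply Theorem \ref{main}. \epfv

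\begin{corollary}\label{rational}
Let $V$ be strongly rational.
\begin{itemize}
\item[(i)] Let $W=\coprod_{n\in\N}W(n)$ be any $\N$-graded weak module. Every derivation $D:V\to W$ with $DV_n\subset W(n)$ for all $n$ equals $w_0$ for some $w\in W(1)$.
\item[(ii)] The identity component of $\Aut(V)$ is reductive, and it is generated by the automorphisms $e^{J_0}$, $J\in V_1$. If $V_1=0$, then $\Aut(V)$ is finite.
\end{itemize}
\end{corollary}
\pf The algebra $V$ is rigid and $\mathcal{C}$ is semisimple. So screening operators are inner, by Proposition \ref{ext}(i). In (i), $W$ is a direct sum of graded simple modules, and $D$ has nonzero components in finitely many of them. We may therefore assume that $W$ is simple, with lowest weight $h$ placed in $W(k)$. Then $D$ has degree $d=h-k$. If $d\ne0$, we use Proposition \ref{ext}(ii). If $d=0$, then $h\ge0$ and Theorem \ref{main} applies. Part (ii) follows from Corollary \ref{aut} and the reductivity of $V_1$ \cite{DM}. \epfv

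\noindent {\bf Example.} Let $V=\mathcal{W}(p)$. The injective hull $I$ of $V$ has Loewy layers $V$, $L\oplus L$, $V$, where $L$ has a two-dimensional lowest weight space of weight one (see \cite{TW}). So $I_{[1]}$ has dimension four and $TI_{[0]}$ has dimension one. By Theorem \ref{noether}, every element of $\Lie\Aut(V)$ is the zero mode of a class in the three-dimensional space $I_{[1]}/TI_{[0]}$. This matches the result $\Aut(V)=PSL_2(\C)$ of \cite{ALM}.

\begin{remark}
{\em Huang has conjectured that every strongly finite algebra is rigid. We do not prove this, and in the nonsemisimple case it remains a hypothesis of Theorem \ref{main}. We also leave open the case of derivations of degree zero with $D\omega\ne0$ into modules that are logarithmic or have negative integral weights. Neither restriction affects Corollary \ref{rational}.}
\end{remark}

\begin{thebibliography}{DLM}

\bibitem[ALM]{ALM} D. Adamovi\'c, X. Lin and A. Milas, ADE subalgebras of the triplet vertex algebra $\mathcal{W}(p)$: $A$-series, {\em Commun. Contemp. Math.} {\bf 15} (2013).

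\bibitem[AM]{AM} D. Adamovi\'c and A. Milas, On the triplet vertex algebra $\mathcal{W}(p)$, {\em Adv. Math.} {\bf 217} (2008).

\bibitem[BDK]{BDK} B. Bakalov, A. De Sole and V. Kac, Computation of cohomology of vertex algebras, {\em Jpn. J. Math.} {\bf 16} (2021).

\bibitem[B]{B} G. Buhl, A spanning set for VOA modules, {\em J. Algebra} {\bf 254} (2002).

\bibitem[CCG]{CCG} K. Costello, T. Creutzig and D. Gaiotto, Higgs and Coulomb branches from vertex operator algebras, {\em J. High Energy Phys.} (2019), no. 3.

\bibitem[DG]{DG} C. Dong and R. Griess, Automorphism groups and derivation algebras of finitely generated vertex operator algebras, {\em Michigan Math. J.} {\bf 50} (2002).

\bibitem[DLM]{DLM} C. Dong, H. Li and G. Mason, Modular-invariance of trace functions in orbifold theory and generalized Moonshine, {\em Comm. Math. Phys.} {\bf 214} (2000).

\bibitem[DM]{DM} C. Dong and G. Mason, Rational vertex operator algebras and the effective central charge, {\em Int. Math. Res. Not.} (2004), no. 56.

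\bibitem[EH]{EH} J. van Ekeren and R. Heluani, The first chiral homology group, arXiv:2103.06322.

\bibitem[EO]{EO} P. Etingof and V. Ostrik, Finite tensor categories, {\em Mosc. Math. J.} {\bf 4} (2004).

\bibitem[F]{F} F. Fiordalisi, Logarithmic intertwining operators and genus-one correlation functions, {\em Commun. Contemp. Math.} {\bf 18} (2016).

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, {\em Mem. Amer. Math. Soc.} {\bf 104} (1993).

\bibitem[GR]{GR} A. Gainutdinov and I. Runkel, Projective objects and the modified trace in factorisable finite tensor categories, {\em Compos. Math.} {\bf 156} (2020).

\bibitem[GZ]{GZ} B. Gui and H. Zhang, How are pseudo-$q$-traces related to (co)ends?, preprint, 2025.

\bibitem[H1]{H1} Y.-Z. Huang, Differential equations, duality and modular invariance, {\em Commun. Contemp. Math.} {\bf 7} (2005).

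\bibitem[H2]{H2} Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, {\em Commun. Contemp. Math.} {\bf 10} (2008).

\bibitem[H3]{H3} Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, {\em J. Pure Appl. Algebra} {\bf 213} (2009).

\bibitem[H4]{H4} Y.-Z. Huang, First and second cohomologies of grading-restricted vertex algebras, {\em Comm. Math. Phys.} {\bf 327} (2014).

\bibitem[H5]{H5} Y.-Z. Huang, Modular invariance of (logarithmic) intertwining operators, {\em Comm. Math. Phys.} {\bf 405} (2024).

\bibitem[HQ]{HQ} Y.-Z. Huang and F. Qi, The first cohomology, derivations and the reductivity of a (meromorphic open-string) vertex algebra, {\em Trans. Amer. Math. Soc.} {\bf 373} (2020).

\bibitem[K]{K} H. Kausch, Symplectic fermions, {\em Nuclear Phys. B} {\bf 583} (2000).

\bibitem[LL]{LL} J. Lepowsky and H. Li, {\em Introduction to Vertex Operator Algebras and Their Representations}, Birkh\"auser, 2004.

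\bibitem[L1]{L1} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, {\em J. Pure Appl. Algebra} {\bf 96} (1994).

\bibitem[L2]{L2} H. Li, The physics superselection principle in vertex operator algebra theory, {\em J. Algebra} {\bf 196} (1997).

\bibitem[L3]{L3} H. Li, Regular representations of vertex operator algebras, {\em Commun. Contemp. Math.} {\bf 4} (2002).

\bibitem[Mc1]{Mc1} R. McRae, On rationality for $C_2$-cofinite vertex operator algebras, arXiv:2108.01898.

\bibitem[Mc2]{Mc2} R. McRae, Deligne tensor products of categories of modules for vertex operator algebras, arXiv:2304.14023.

\bibitem[M]{M} A. Milas, Logarithmic intertwining operators and vertex operators, {\em Comm. Math. Phys.} {\bf 277} (2008).

\bibitem[My]{My} M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, {\em Duke Math. J.} {\bf 122} (2004).

\bibitem[Q]{Q} F. Qi, First cohomologies of affine, Virasoro and lattice vertex operator algebras, {\em Lett. Math. Phys.} {\bf 112} (2022).

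\bibitem[TW]{TW} A. Tsuchiya and S. Wood, The tensor structure on the representation category of the $\mathcal{W}_p$ triplet algebra, {\em J. Phys. A} {\bf 46} (2013).

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, {\em J. Amer. Math. Soc.} {\bf 9} (1996).

\end{thebibliography}

\end{document}
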